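\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ls}{\lesssim}
\newcommand{\nx}{\nabla_x}
\newcommand{\tr}{v\cdot\nabla_x}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pp}{\mathscr{P}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
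\newcommand{\nm}[1]{\Vert #1\Vert}

\begin{document}

\title[Diffusive limit of the steady non-cutoff Boltzmann equation]{Diffusive Limit of the Steady Boltzmann Equation without Angular Cutoff in Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The construction of steady Boltzmann flows in three-dimensional domains, and the passage to their fluid limit, have so far required Grad's angular cutoff. We remove it. For every inverse power law and every smooth bounded domain with a diffusely reflecting wall, we prove that each nondegenerate solution of the steady Navier--Stokes--Fourier system, of any size, is the limit of nonnegative steady Boltzmann solutions. The error is $O(\e)$ in $L^2$, which is optimal. We also construct steady states at any fixed Knudsen number for small wall data. The proof couples an $L^3$ kernel estimate to a De Giorgi estimate with Gaussian barriers.
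\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Molecules that repel each other by an inverse power of their distance undergo infinitely many grazing collisions. The Boltzmann operator of such a gas acts as a fractional diffusion in velocity, a feature which Grad's cutoff suppresses. We keep the grazing collisions and study a gas in a closed vessel, driven by the temperature and the tangential motion of the wall.

Let $\Omega\subset\R^3$ be a smooth, bounded, connected domain with outward normal $n$. It need not be convex. The density $F^\e(x,v)$ solves
\begin{align}\label{boltzmann}
\left\{
\begin{array}{l}
\tr F^\e=\e^{-1}Q(F^\e,F^\e)\ \ \text{ in}\ \ \Omega\times\R^3,\\[4pt]
\displaystyle F^\e(x,v)=M_w(x,v)\int_{w\cdot n>0}F^\e(x,w)(w\cdot n)\ud w\ \ \text{ for}\ \ x\in\p\Omega,\ \ v\cdot n<0,\\[10pt]
\displaystyle\iint_{\Omega\times\R^3}F^\e\ud v\ud x=|\Omega|.
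\end{array}
\right.
\end{align}
Here $\e$ is the Knudsen number, and the wall Maxwellian is
\[
M_w=\frac{1}{2\pi T_w^2}\exp\Big(-\frac{|v-\e u_w|^2}{2T_w}\Big),\qquad T_w=1+\e\theta_w(x),\qquad u_w(x)\cdot n(x)=0.
\]
The collision operator is
\[
Q(G,F)=\int_{\R^3}\int_{\mathbb S^2}\cB\,\big(G_*'F'-G_*F\big)\ud\sigma\ud v_*,\qquad
v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma,
\]
with $\cB=|v-v_*|^\gamma\,\mathfrak b(\vartheta)$, where $\vartheta$ is the angle between $\sigma$ and $v-v_*$. After the usual symmetrization, $\mathfrak b$ is supported in $(0,\frac\pi2]$. On that interval we assume
\begin{align}\label{kernel-assumption}
\vartheta^{2+2s}\mathfrak b(\vartheta)\simeq1,\qquad \lim_{\vartheta\to0}\vartheta^{2+2s}\mathfrak b(\vartheta)\ \text{ exists},\qquad 0<s<1,\qquad -1\le\gamma+2s\le2.
\end{align}
Inverse power laws have $\gamma=1-4s$, so all of them are included.

As $\e\to0$ one expects the steady Navier--Stokes--Fourier system
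\begin{align}\label{nsf}
\left\{
\begin{array}{l}
u\cdot\nx u+\nx\mathfrak p=\kappa_1\Delta u,\quad \nx\cdot u=0,\quad u\cdot\nx\theta=\kappa_2\Delta\theta\ \ \text{ in}\ \ \Omega,\\[4pt]
u=u_w,\quad\theta=\theta_w\ \ \text{ on}\ \ \p\Omega,
\end{array}
\right.
\end{align}
with $\kappa_1,\kappa_2>0$ defined in \eqref{transport-coef}. We call a solution \emph{nondegenerate} if the linearized problem
\begin{align}\label{nondeg}
u\cdot\nx b+b\cdot\nx u+\nx\pi=\kappa_1\Delta b,\qquad\nx\cdot b=0,\qquad b\in H^1_0(\Omega),
\end{align}
has only the solution $b=0$.

\subsection{Notation}

Put $\br v=(1+|v|^2)^{1/2}$ and
\[
\mu=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad \psi=\mu^{-1/4},\qquad \nu=\br v^{\gamma+2s}.
\]
All inner products carry the weight $\mu$: we write $\br{f,h}_v=\int fh\,\mu\ud v$ and $\br{f,h}=\int_\Omega\br{f,h}_v\ud x$, with norms $|\cdot|_2$ and $\nm\cdot_2$. The same brackets denote the associated dualities. We also use
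\[
\nm f_3=\nm{\br v\mu^{1/2}f}_{L^3(\Omega\times\R^3)},\qquad \nm f_\psi=\operatorname{ess\,sup}|f|/\psi .
\]
By H\"older's inequality, $\nm f_2\ls\big\Vert|f|_2\big\Vert_{L^3(\Omega)}\ls\nm f_3$.

The phase boundary $\Sigma=\p\Omega\times\R^3$ has the outgoing and incoming parts $\Sigma_\pm=\{\pm v\cdot n>0\}$. With the signed measure $\mathrm d\Sigma=\mu\,(v\cdot n)\ud v\ud S_x$, set
\[
|f|_{\Sigma_\pm}^2=\pm\int_{\Sigma_\pm}f^2\ud\Sigma,\qquad \pp f=\sqrt{2\pi}\int_{v\cdot n>0}f\mu\,(v\cdot n)\ud v .
\]
A function $r$ on $\Sigma_-$ has \emph{zero flux} if $\int_{v\cdot n<0}r\mu\,(v\cdot n)\ud v=0$ for a.e.\ $x\in\p\Omega$.

Let $P$ be the $\br{\cdot,\cdot}_v$-orthogonal projection onto $\cN=\operatorname{span}\{1,v,|v|^2\}$, and $f^\perp=f-Pf$. Put
\[
A=v\otimes v-\tfrac13|v|^2I,\qquad B=\tfrac12(|v|^2-5)v,\qquad Du=\nx u+(\nx u)^T,\qquad f_\pm=\max\{\pm f,0\}.
\]
Constants, including those implicit in $\ls$, may depend on $\Omega$, $\cB$ and the chosen fluid solution, but not on $\e$.

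\subsection{Main Results}

We solve \eqref{boltzmann} in the sense of distributions, with $F^\e/\mu$ in the class $\cW_b$ of Section~\ref{sec:remainder-eq}, whose elements have traces on $\Sigma$.

\begin{theorem}[Diffusive limit]\label{thm:main}
Assume \eqref{kernel-assumption}. Let $(u,\theta,\mathfrak p)$ be a nondegenerate solution of \eqref{nsf}, smooth on $\overline\Omega$, and set
\begin{align}\label{f1}
f_1=\bar\theta+u\cdot v+\theta\,\frac{|v|^2-5}2,\qquad \bar\theta=\frac1{|\Omega|}\int_\Omega\theta .
\end{align}
For all sufficiently small $\e>0$, problem \eqref{boltzmann} has a solution $F^\e=\mu(1+\e f^\e)\ge0$ such that
\begin{align}\label{main}
\nm{f^\e-f_1}_2\ls\nm{f^\e-f_1}_3\ls\e,\qquad |F^\e-\mu|\ls\e\mu^{3/4}.
\end{align}
Moreover, Newton's and Fourier's laws hold in the form
\begin{align}\label{laws}
\Big\Vert\e^{-2}\!\int AF^\e\ud v-\big(u\otimes u-\tfrac13|u|^2I-\kappa_1Du\big)\Big\Vert_{L^2(\Omega)}
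+\Big\Vert\e^{-2}\!\int BF^\e\ud v-\tfrac52\big(\theta u-\kappa_2\nx\theta\big)\Big\Vert_{L^2(\Omega)}\ls\e^{\frac12}.
\end{align}
\end{theorem}

\begin{remark}
No smallness or dynamical stability of $(u,\theta)$ is required. Testing \eqref{nondeg} with $b$ shows that nondegeneracy is automatic when $Du$ is small in $L^\infty$. Thus the theorem applies to every smooth $\theta_w$ if the wall is at rest, or if an axisymmetric vessel rotates rigidly about its axis at any speed.
\end{remark}

\begin{remark}
The rate in \eqref{main} is optimal. If $u=0$ and $\theta$ is not constant, then $\br{B,f_1}_v=0$ and \eqref{laws} give $\nm{f^\e-f_1}_2\gtrsim\nm{\br{B,f^\e}_v}_{L^2(\Omega)}\gtrsim\e$.
\end{remark}

The same estimates give steady states outside the fluid regime.

\begin{theorem}[Fixed Knudsen number]\label{thm:fixed}
Assume \eqref{kernel-assumption} and fix any $\e>0$. There are $\alpha_\e,C_\e>0$ such that, if $\alpha:=\nm{u_w}_{L^\infty}+\nm{\theta_w}_{L^\infty}\le\alpha_\e$, then \eqref{boltzmann} has a solution $F^\e\ge0$ with $|F^\e-\mu|\le C_\e\alpha\,\mu^{3/4}$.
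\end{theorem}

\begin{remark}
Both solutions are obtained from Schauder's theorem. We do not prove uniqueness, nor convergence of $f^\e$ in $L^\infty$.
\end{remark}

\subsection{Overview of the Method}

With angular cutoff, steady states near a Maxwellian in general domains were constructed by Esposito, Guo, Kim and Marra \cite{EGKM13}; see also \cite{DHWZ,Medina}. In \cite{EGKM18} they derived the steady Navier--Stokes--Fourier system for hard spheres and small data, with an $L^2$ error $O(\e^{1/2})$. Ouyang and Wu \cite{OW23} treated small in-flow data. The pointwise bounds in this theory come from Duhamel's formula along characteristics, which needs a finite collision frequency.

Without cutoff, the perturbative theory of \cite{GS,AMUXY12} has been extended to evolution problems in a channel \cite{DLSS} and in general domains \cite{Deng}. Conditional $L^\infty$ bounds up to the boundary are proved in \cite{OS}. The Navier--Stokes limit is known for time-dependent solutions without boundary \cite{Ars,JXZ}, and for renormalized solutions with incoming data \cite{JZ}. For the Landau equation we refer to \cite{CM,OW26} and, for boundary-driven nonequilibrium, to \cite{KS}. We know of no earlier existence theorem for \eqref{boltzmann} without cutoff in a three-dimensional bounded domain, at any Knudsen number, and of no diffusive limit for it.

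The difficulty is that the equation is quasilinear. The remainder $R=f^\e-f_1$ enters the coefficients of the fractional diffusion, so $\e R$ must be small pointwise. The standard kernel estimate has the form
\begin{align}\label{old}
\nm{PR}_2\ls\e^{-1}\nm{R^\perp}_2+\cdots.
\end{align}
Together with the energy estimate, it closes only for small $f_1$, and then gives $\nm R_2\ls\e^{1/2}$. The passage from $L^2$ to $L^\infty$ on the scale of the mean free path costs $\e^{-3/2}$, which leaves no power of $\e$ to spare.

We use the kernel estimate of Ouyang \cite{Ouyang} for neutron transport, which originates in the work of Guo and Wu \cite{GW}. It pairs the equation with two test functions whose singular contributions cancel, and so removes the factor $\e^{-1}$ from \eqref{old}. A version for cutoff Boltzmann, with test functions built from the Poisson and Stokes problems, is in \cite{OW23}. We build them instead from the adjoint of the linearization of \eqref{nsf}, in the spirit of Schatz's duality argument \cite{Schatz}, so that convection by $f_1$ is absorbed exactly. We also work in $L^3$, the largest exponent for which the boundary terms are controlled by the energy alone. Schematically, with $\widetilde R=R-\e f_2$ and $f_2$ the next term of the Hilbert expansion,
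\begin{align*}
\e^{-\frac12}\nm{\widetilde R^\perp}_\cH+|(1-\pp)\widetilde R|_{\Sigma_+}&\ls o(1)\nm{\widetilde R}_3+\e,\\
\nm{P\widetilde R}_3&\ls\nm{\widetilde R^\perp}_3+|(1-\pp)\widetilde R|_{\Sigma_+}+\e,\\
\e\nm R_\psi&\ls\nm R_3+\e^2,
\end{align*}
where $\cH$ is the dissipation space. These three bounds close by interpolation.

The third bound replaces Duhamel's formula. De Giorgi's method was applied to the non-cutoff equation in \cite{IS,AMSY,Deng,OS}, and we take from \cite{IS} the comparison with a fractional Kolmogorov equation. Barriers at large velocities appear in \cite{GPV,IMS}. Here we show that $\mu^{3/4}$ is a strict supersolution at large velocities, and we handle the nonlocal boundary condition with a barrier that is small on most of $\Sigma_+$. Nonnegativity is obtained by modifying the equation through the positive part of the solution, a device used with cutoff in \cite{AEMN}.

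Section~\ref{sec:asymptotic} describes the collision operator and the expansion. Section~\ref{sec:remainder-eq} formulates the linear problem for the remainder, and Section~\ref{sec:remainder-est} estimates and solves it. Theorems~\ref{thm:main} and~\ref{thm:fixed} are proved in Sections~\ref{sec:limit} and~\ref{sec:fixed}.

\section{Asymptotic Analysis}\label{sec:asymptotic}

Writing $F^\e=\mu(1+\e f)$ turns the equation into
\begin{align}\label{f-eq}
\tr f+\e^{-1}Lf=\Gamma(f,f),\qquad \Gamma(g,f)=\mu^{-1}Q(\mu g,\mu f),\qquad Lf=-\Gamma(1,f)-\Gamma(f,1).
\end{align}
The operator $L$ is symmetric for $\br{\cdot,\cdot}_v$ and has null space $\cN$.

\subsection{Collision Operator}

Let $\cH$ be the completion of $C_c^\infty(\R^3)$ for the norm
\[
|f|_\cH^2=\iiint\cB\,\Big\{\mu_*(h'-h)^2+h_*^2\big(\sqrt{\mu'}-\sqrt\mu\big)^2\Big\}\ud\sigma\ud v_*\ud v,\qquad h=\sqrt\mu\,f.
\]
Let $\cH'$ be its dual with respect to $\br{\cdot,\cdot}_v$. We denote by $\nm\cdot_\cH$ and $\nm\cdot_{\cH'}$ the norms of $L^2(\Omega;\cH)$ and $L^2(\Omega;\cH')$.

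The next statement collects \cite[Propositions 2.1 and 2.2]{AMUXY12} and \cite[Theorem 1.2]{AMUXY13}; see also \cite{GS,MS}. These hold for $\gamma>\max\{-3,-\frac32-2s\}$, which follows from \eqref{kernel-assumption}.

\begin{proposition}[Dissipation norm]\label{prop:amuxy}
We have
\begin{gather}
|\br v^{\gamma/2}\mu^{1/2}f|_{H^s}+|\nu^{1/2}f|_2\ls|f|_\cH\ls|\nu^{1/2}\mu^{1/2}f|_{H^s},\qquad \br{Lf,f}_v\simeq|f^\perp|_\cH^2,\label{coercive}\\
|\br{\Gamma(g,f),h}_v|\ls|g|_2\,|f|_\cH\,|h|_\cH.\label{trilinear}
\end{gather}
\end{proposition}

In particular, $\cH$ contains $\psi$ and all polynomials. Moreover,
\begin{align}\label{interpolation}
\nm f_3^3\ls\nm f_\psi\nm f_\cH^2,
\end{align}
because $\br v^3\mu^{5/4}\ls\nu\mu$.

Put $\mathcal E(f)=-\br{\Gamma(1,f),f}_v=\frac12\iiint\cB\mu\mu_*(f'-f)^2$. Since $\br{Lf,f}_v=\frac14\iiint\cB\mu\mu_*(f'+f_*'-f-f_*)^2\le2\mathcal E(f)$, Proposition~\ref{prop:amuxy} gives
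\begin{align}\label{dirichlet}
|f|_\cH^2\simeq\mathcal E(f)+|Pf|_2^2\simeq\mathcal E(f)+|\nu^{1/2}f|_2^2.
\end{align}
We will use the following consequences without further comment.
\begin{itemize}
\item If $f_j\to f$ in $\cH$, and $\beta_j\to\beta$ pointwise with uniformly bounded Lipschitz constants, then $\beta_j(f_j)\to\beta(f)$ in $\cH$. This follows from \eqref{dirichlet} by dominated convergence.
\item Multiplication by $\chi\in W^{1,\infty}(\R^3)$ is bounded on $\cH$, since $\iint\cB\mu_*\min\{|v'-v|^2,1\}\ud\sigma\ud v_*\ls\nu$. Hence $\chi(v/j)f\to f$ in $\cH$ for a smooth cutoff $\chi$.
\end{itemize}

For $\varphi\in\cN$, integration in $\sigma$ gives $\br{\Gamma(g,f),\varphi}_v=C\iint\mu\mu_*g_*f\,|v-v_*|^\gamma(\varphi_*-\varphi)$. Therefore
\begin{align}\label{conservation}
\br{\Gamma(g,f),1}_v=0,\qquad P\big[\Gamma(g,f)+\Gamma(f,g)\big]=0,\qquad |P\Gamma(g,f)|\ls\br v^2\nm g_\psi\nm f_\psi .
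\end{align}
Expanding $\Gamma(e^{th},e^{th})=0$ to second order in $t$ and polarizing, we also get
\begin{align}\label{quadratic}
\Gamma(h,k)+\Gamma(k,h)=L(hk)\qquad\text{for }h,k\in\cN.
\end{align}

Pointwise information comes from the Carleman representation and the cancellation lemma \cite[Sections 4 and 5]{Sil16}:
\begin{align}\label{carleman}
Q(G,F)=\frac12\int_{\R^3}K_G(v,z)\big[F(v+z)+F(v-z)-2F(v)\big]\ud z+C\big(|\cdot|^\gamma*G\big)F,
\end{align}
where $K_G=4|z|^{-1}\int_{w\perp z}G(v+w)(|z|^2+|w|^2)^{(\gamma-1)/2}\,\mathfrak b(\vartheta)\ud w$ and $\tan\frac\vartheta2=|z|/|w|$. By \eqref{kernel-assumption},
\begin{align}\label{K}
K_G(v,z)=|z|^{-3-2s}\int_{w\perp z}G(v+w)\,|w|^{\gamma+2s+1}\,a\big(|z|/|w|\big)\ud w,
\end{align}
with a bounded function $a\ge0$ such that $a(0+)>0$.

\begin{lemma}[Gaussian barrier]\label{lem:barrier}
Let $|g|\le\psi$. Then:
\begin{enumerate}
\item[(i)] $|\Gamma(g,\psi)|\ls\nu\psi$;
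\item[(ii)] $\Gamma(1,\psi)\le-c\,\nu\psi$ for large $|v|$, with $c>0$;
\item[(iii)] $|\Gamma(g,f)|\ls\br v^{-2s}\nu\psi$ whenever $|f|+|\nabla_vf|+|\nabla_v^2f|\le\br v^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=\mu g$, so that $|G|\le\mu^{3/4}$. The last term of \eqref{carleman} is $O(\br v^{-2s}\nu|F|)$, which is harmless in all three claims. Write $\varrho=|z|$, $t=v\cdot z/\varrho$, and let $v_\perp$ be the projection of $v$ onto $z^\perp$. For $w\perp z$ we have $|v+w|^2=t^2+|v_\perp+w|^2$. Since $\gamma+2s+1\ge0$, \eqref{K} gives
\begin{align}\label{K-bound}
|K_G(v,z)|\ls\varrho^{-3-2s}\,\br v\,\nu\,e^{-3t^2/8}.
\end{align}
This settles (i) and (iii) for $|v|\le1$. For $|v|\ge1$ we integrate functions of $(\varrho,t)$ using $\mathrm dz=2\pi|v|^{-1}\varrho^2\ud\varrho\ud t$, $|t|\le|v|$.

Take $F=\mu\psi=\mu^{3/4}$. Then
\[
e^{-3t^2/8}\big[F(v+z)+F(v-z)-2F(v)\big]=F(v)\,h(t,\varrho),\qquad h=e^{-\frac38(t+\varrho)^2}+e^{-\frac38(t-\varrho)^2}-2e^{-\frac38t^2}.
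\]
As $\int_\R|h|\ud t\ls\min\{\varrho^2,1\}$, the function $\varrho^{-1-2s}h$ is integrable, and (i) follows.

If $G=\mu$, then \eqref{K} shows that $\varrho^{3+2s}K_\mu/(|v|\nu)$ tends to a positive multiple of $e^{-t^2/2}$ as $|v|\to\infty$ with $(\varrho,t)$ fixed. By dominated convergence, $\Gamma(1,\psi)/(\nu\psi)$ tends to a positive multiple of
\[
\int_0^\infty\!\!\int_\R e^{-t^2/2}\Big(e^{-\frac34t\varrho-\frac38\varrho^2}-1\Big)\ud t\,\frac{\mathrm d\varrho}{\varrho^{1+2s}}
=\sqrt{2\pi}\int_0^\infty\frac{e^{-3\varrho^2/32}-1}{\varrho^{1+2s}}\ud\varrho<0.
\]
This proves (ii).

In (iii), $F=\mu f$ satisfies $|F|+|\nabla^2F|\ls\mu^{7/8}$. For $\varrho\le|v|/20$, its second difference is $O\big(\min\{\varrho^2,1\}\br v^{-2}\mu^{3/4}\big)$, because $\frac78(\frac{19}{20})^2>\frac34$. For $\varrho>|v|/20$, we use $|F|\ls\mu^{3/4}$ and bound the three Gaussians in $h$ separately. This part contributes at most $C\nu\mu^{3/4}\int_{|v|/20}^\infty\varrho^{-1-2s}\ud\varrho\ls\br v^{-2s}\nu\mu^{3/4}$.
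\end{proof}

\subsection{Interior Solution}

By \eqref{coercive} there are unique $\hat A,\hat B\in\cH$, orthogonal to $\cN$, with $L\hat A=A$ and $L\hat B=B$. By rotation invariance and parity, $\br{\hat A_{ij},B_k}_v=\br{\hat B_k,A_{ij}}_v=0$ and
\begin{align}\label{transport-coef}
\br{\hat A_{ij},A_{kl}}_v=\kappa_1\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\br{\hat B_i,B_j}_v=\tfrac52\kappa_2\delta_{ij},
\end{align}
with $\kappa_1,\kappa_2>0$.

\begin{proposition}[Burnett functions]\label{prop:burnett}
We have $|\hat A|+|\hat B|\ls\psi$.
\end{proposition}

The proof is given in Section~\ref{sec:wellposed}. It rests on Section~\ref{sec:pointwise}, where $\hat A$ and $\hat B$ do not appear.

For $f_1$ as in \eqref{f1} and $h=p+b\cdot v+c\,\frac{|v|^2-5}2$, Gaussian integration gives
\begin{align}\label{moments}
(v_kh)^\perp=b_lA_{kl}+cB_k,\quad \br{f_1h,A}_v=u\otimes b+b\otimes u-\tfrac23(u\cdot b)I,\quad \br{f_1h,B}_v=\tfrac52(cu+\theta b).
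\end{align}
Since $\nx\cdot u=0$, we have $\tr f_1=A:\nx u+B\cdot\nx\theta$. Define
\[
S_1=\Gamma(f_1,f_1)-\tr f_1,\qquad f_2=\tfrac12(f_1^2)^\perp-\hat A:\nx u-\hat B\cdot\nx\theta+\mathfrak p+\tfrac13|u|^2,
\]
where the constant in $\mathfrak p$ is chosen so that $\br{f_2,1}=0$. By \eqref{quadratic}, $Lf_2=S_1$. By \eqref{transport-coef} and \eqref{moments},
\begin{align}\label{f2-moments}
\br{f_2,v}_v=0,\qquad\br{f_2,A}_v=u\otimes u-\tfrac13|u|^2I-\kappa_1Du,\qquad\br{f_2,B}_v=\tfrac52(\theta u-\kappa_2\nx\theta).
\end{align}
As $\br{f_2,\frac13|v|^2}_v=\mathfrak p+\frac13|u|^2$, the equations in \eqref{nsf} yield
\begin{align}\label{solvability}
P(\tr f_2)=0.
\end{align}

\subsection{Matching Procedure}

The boundary condition in \eqref{boltzmann} reads $1+\e f=m(1+\e\pp f)$ on $\Sigma_-$, where
\[
m=\frac{M_w}{\sqrt{2\pi}\,\mu}=1+\e\Big(u_w\cdot v+\theta_w\frac{|v|^2-4}2\Big)+O(\e^2\psi).
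\]
The function $m-1$ has zero flux, because $u_w\cdot n=0$. Since $\pp|v|^2=4$, we have $\pp f_1=\bar\theta-\frac12\theta_w$. The terms of order one therefore cancel in the mismatch
\begin{align}\label{r1}
r_1:=\e^{-1}\big[m(1+\e\pp f_1)-1-\e f_1\big]=O(\e\psi).
\end{align}
Its flux vanishes because $\br{f_1,v\cdot n}_v=u_w\cdot n=0$. We will not need a boundary layer.

\section{Remainder Equation}\label{sec:remainder-eq}

Set $f=f_1+R$ in \eqref{f-eq}, and freeze the coefficient in the quadratic term. For a given function $g$, let
\[
\cG R=\Gamma(f_1,R)+\Gamma(R,f_1)+\Gamma(g,R)^\perp,\qquad \cL R=\tr R+\e^{-1}LR-\cG R.
\]
The projection in the last term of $\cG R$ ensures that $P\cG R=0$. By \eqref{conservation}, it has no effect when $g=R$. We study the linear problem
\begin{align}\label{remainder}
\left\{
\begin{array}{l}
\cL R=S\ \ \text{ in}\ \ \Omega\times\R^3,\\[3pt]
R=m\pp R+r\ \ \text{ on}\ \ \Sigma_-,\\[3pt]
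\br{R,1}=0.
\end{array}
\right.
\end{align}
The data are called \emph{admissible} if $PS=0$ and $r$ has zero flux. Problem \eqref{boltzmann} is \eqref{remainder} with $g=R$ and $(S,r)=(S_1,r_1)$.

\begin{lemma}\label{lem:source}
Under the assumptions of Theorem~\ref{thm:main}, the pair $(S_1,r_1)$ is admissible and
\begin{align}\label{source1}
\nm{S_1/\nu}_\psi\ls1,\qquad\nm{r_1}_\psi+\nm{m-1}_\psi\ls\e.
\end{align}
If $\nm g_3\le1$ and $R$ solves \eqref{remainder} with these data, then $\widetilde R=R-\e f_2$ solves \eqref{remainder} with admissible data satisfying
\begin{align}\label{source2}
\nm{\widetilde S}_{\cH'}+|\widetilde r|_{\Sigma_-}\ls\e.
\end{align}
\end{lemma}

\begin{proof}
The first assertion follows from $S_1=Lf_2$, Lemma~\ref{lem:barrier}(iii) and \eqref{r1}. For the second, we compute
\[
\widetilde S=\e(\cG f_2-\tr f_2),\qquad\widetilde r=r_1+\e(m\pp f_2-f_2).
\]
These are admissible by \eqref{solvability} and $\br{f_2,v}_v=0$. The bound follows from \eqref{trilinear} and Proposition~\ref{prop:burnett}.
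\end{proof}

We work in the spaces
\[
\cW=\big\{f\in L^2(\Omega;\cH):\tr f\in L^2(\Omega;\cH')\big\},\qquad\cW_b=\big\{f\in\cW:\nm f_\psi<\infty\big\}.
\]
Bouchut's hypoelliptic estimate \cite{Bouchut}, applied to time-independent functions after a cutoff in time, states that on $\R^3\times\R^3$
\begin{align}\label{bouchut}
\nm U_{H^{s/(1+2s)}(\R^6)}\ls\nm U_{L^2_xH^s_v}+\nm{\tr U}_{L^2_xH^{-s}_v}.
\end{align}
By localization and dominated convergence, a set that is bounded in $\cW$ and in $\nm\cdot_\psi$ is relatively compact for $\nm\cdot_3$.

The following lemma is a variant of the trace theory in \cite{Mischler,CM}.

\begin{lemma}[Green's identity]\label{lem:green}
Each $f\in\cW$ has a trace on $\Sigma$, with $(v\cdot n)f\in L^2_{\rm loc}(\mathrm dv\,\mathrm dS_x)$. An inequality $f\le h$, with $h$ continuous on $\overline\Omega\times\R^3$, passes to the trace. If $\beta'$ is bounded and Lipschitz and $\varphi\in C_c^\infty(\R^6)$, then
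\begin{align}\label{green}
\br{\tr f,\beta'(f)\varphi}+\br{\beta(f),\tr\varphi}=\int_\Sigma\beta(f)\varphi\ud\Sigma.
\end{align}
Furthermore:
\begin{enumerate}
\item[(a)] If $f\le0$ on $\Sigma_-$, then $\br{\tr f,f_+}\ge0$.
\item[(b)] If $f\in\cW_b$, then \eqref{green} holds for $\beta(y)=y^2$, also with $\varphi=1$. It holds for $\beta(y)=y$ with $\varphi=\xi(x)e(v)$, where $\xi\in W^{1,3/2}(\Omega)$ and $e\in\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $n$ smoothly to $\overline\Omega$, and fix a cutoff $\chi(v)$. Take a partition of unity in $x$, and translate and mollify each piece of $\chi f$ in $x$, using only values inside $\Omega$. Translation and mollification commute with $\tr$. We obtain $f_j\in C^\infty(\overline\Omega;H^s)$, supported in a fixed ball of velocities, with $f_j\to\chi f$ in $L^2_xH^s_v$ and $\tr f_j\to\tr(\chi f)$ in $L^2_xH^{-s}_v$.

The divergence theorem applied to $(v\cdot n)(f_j-f_k)^2$ shows that $(v\cdot n)f_j$ is Cauchy in $L^2(\mathrm dv\,\mathrm dS_x)$. This defines the trace. Both \eqref{green} and the assertion on inequalities pass to the limit.

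For (a), take $\beta(y)=\int_0^y\min\{\tau_+,k\}\ud\tau$ and $\varphi=\chi(v/j)$ on $\overline\Omega$, and let $j,k\to\infty$. In (b), $f$ is bounded on the support of $\varphi$, so $\beta(y)=y^2$ is allowed. The remaining claims follow by density, since $|f|\ls\psi$ in $\Omega\times\R^3$ and on $\Sigma$.
\end{proof}

Thus a solution $R\in\cW_b$ of \eqref{remainder} satisfies, for finite sums $\varphi$ of products as in (b),
\begin{align}\label{weak}
\int_\Sigma R\varphi\ud\Sigma-\br{R,\tr\varphi}+\e^{-1}\br{L\varphi,R}=\br{\cG R+S,\varphi}.
\end{align}

\section{Remainder Estimate}\label{sec:remainder-est}

In this section $0<\e\le1$. We use only that $u$ and $\theta$ are smooth, that $u$ is divergence free and nondegenerate, and that $m-1$ has zero flux. Put
\begin{gather*}
\eta=\e^{\frac12}\big(\nm{f_1}_\psi+\nm g_\psi\big)+\nm g_3+\e^{-\frac12}\nm{m-1}_\psi,\\
X(R)=\nm R_3+\e^{-\frac12}\nm{R^\perp}_\cH+|(1-\pp)R|_{\Sigma_+}.
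\end{gather*}

\begin{theorem}[Remainder estimate]\label{thm:remainder}
There are $\eta_1\in(0,1]$ and $C_1,C_2\ge1$, independent of $\e$, $g$ and $m$, with the following property. Suppose that $\eta\le\eta_1$ and $\sg:=1+\e(f_1+g)\ge0$. Then every solution $R\in\cW_b$ of \eqref{remainder} with admissible data satisfies
\begin{align}
X(R)&\le\frac{\e}{2C_1}\nm R_\psi+C_2\big(\nm S_{\cH'}+|r|_{\Sigma_-}\big),\label{est-X}\\
\e\nm R_\psi&\le C_1\big(\nm R_3+\e^2\nm{S/\nu}_\psi+\e\nm r_\psi\big).\label{est-infty}
\end{align}
If the data are admissible and $\nm{S/\nu}_\psi+\nm r_\psi<\infty$, then \eqref{remainder} has exactly one solution in $\cW_b$.
\end{theorem}

The theorem follows from the energy, kernel and pointwise estimates below. In the first two, $R\in\cW_b$ solves \eqref{remainder} with admissible data and $\eta\le1$. We abbreviate
\[
X=X(R),\qquad Z=\nm S_{\cH'}+|r|_{\Sigma_-},\qquad q=(m-1)\pp R+r.
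\]
Thus $R=\pp R+q$ on $\Sigma_-$, and $q$ has zero flux.

\subsection{Energy Estimate}

\begin{lemma}[Energy estimate]\label{lem:energy}
We have $\ \e^{-\frac12}\nm{R^\perp}_\cH+|(1-\pp)R|_{\Sigma_+}+|q|_{\Sigma_-}\ls\eta X+Z$.
\end{lemma}

\begin{proof}
Since $\nm R_2+\nm R_\cH\ls X$, the trilinear estimate and the equation give
\begin{align}\label{G-bound}
\nm{\cG R}_{\cH'}\ls\e^{-\frac12}\eta X,\qquad\nm{\tr R}_{\cH'}\ls\e^{-\frac12}X+Z.
\end{align}
Use \eqref{green} with $\beta(y)=y^2$ and $\varphi=\chi(v)\,v\cdot n$, where $\chi\ge0$ is a cutoff. We get
\[
\nm{\pp R}_{L^2(\p\Omega)}^2\ls|(1-\pp)R|_{\Sigma_+}^2+\int_\Sigma R^2\chi\,(v\cdot n)\ud\Sigma\ls X^2+X\big(\e^{-\frac12}X+Z\big).
\]
As $\nm{m-1}_\psi\le\e^{1/2}\eta$, it follows that $|q|_{\Sigma_-}\ls\eta X+Z$.

Because $q$ has zero flux, $\int_\Sigma R^2\ud\Sigma=|(1-\pp)R|_{\Sigma_+}^2-|q|_{\Sigma_-}^2$. Pair the equation with $R$ and use $P(\cG R+S)=0$:
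\[
\tfrac12|(1-\pp)R|_{\Sigma_+}^2+\e^{-1}\br{LR,R}=\tfrac12|q|_{\Sigma_-}^2+\br{\cG R+S,R^\perp}.
\]
The claim follows from \eqref{coercive}, \eqref{G-bound} and Young's inequality.
\end{proof}

\subsection{Kernel Estimate}

\begin{lemma}[Kernel estimate]\label{lem:kernel}
We have $\ \nm{PR}_3\ls\nm{R^\perp}_3+\eta X+Z$.
\end{lemma}

\begin{proof}
Write $PR=p+b\cdot v+c\,\frac{|v|^2-5}2$. We solve, in turn, the adjoint problems
\begin{align}\label{adjoint}
\left\{
\begin{array}{l}
-\kappa_2\Delta\zeta-u\cdot\nx\zeta=\frac25|c|c,\qquad\zeta|_{\p\Omega}=0,\\[4pt]
-\kappa_1\Delta\xi-(D\xi)u-\nx\pi=|b|b+\frac52\theta\nx\zeta,\qquad\nx\cdot\xi=0,\qquad\xi|_{\p\Omega}=0,\qquad\int_\Omega\pi=0.
\end{array}
\right.
\end{align}
They are compact perturbations of the Dirichlet and Stokes problems, which are uniquely solvable in $W^{2,3/2}$ for data in $L^{3/2}$ \cite[Chapter IV]{Galdi}. The first operator is injective by the energy identity. The second is the transpose of \eqref{nondeg} on divergence-free fields in $H^1_0$, so it is injective by the Fredholm alternative. Hence \eqref{adjoint} is solvable, and
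\[
\Theta:=\nm{(\xi,\zeta)}_{W^{2,3/2}}+\nm\pi_{W^{1,3/2}}\ls\nm{(b,c)}_{L^3}^2.
\]
By the Sobolev and trace theorems, $\Theta$ controls $(\nx\xi,\nx\zeta,\pi)$ in $L^3(\Omega)$ and in $L^2(\p\Omega)$.

We use the pair of test functions
\[
\varphi_0=\xi\cdot v+\zeta\,\frac{|v|^2-5}2,\qquad\varphi_1=\hat A:\nx\xi+\hat B\cdot\nx\zeta+\pi .
\]
They satisfy $\tr\varphi_0=A:\nx\xi+B\cdot\nx\zeta=L\varphi_1$. Since $\varphi_0$ takes values in $\cN$ and vanishes on $\Sigma$, \eqref{weak} with $\varphi=\varphi_0$ says that $\br{L\varphi_1,R}=0$. The singular term therefore drops out of \eqref{weak} with $\varphi=\varphi_1$, leaving
\begin{align}\label{cancelled}
-\br{R,\tr\varphi_1}-\br{\cG R,\varphi_1}=\br{S,\varphi_1}-\int_\Sigma R\varphi_1\ud\Sigma.
\end{align}
By \eqref{quadratic}, \eqref{transport-coef} and \eqref{moments},
\begin{align*}
\br{PR,\tr\varphi_1}&=\int_\Omega\Big\{b\cdot(\kappa_1\Delta\xi+\nx\pi)+\tfrac52\kappa_2\,c\,\Delta\zeta\Big\},\\
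\br{\Gamma(f_1,PR)+\Gamma(PR,f_1),\varphi_1}&=\br{f_1PR,L\varphi_1}=\int_\Omega\Big\{b\cdot(D\xi)u+\tfrac52(cu+\theta b)\cdot\nx\zeta\Big\}.
\end{align*}
By \eqref{adjoint}, these two expressions add up to $-\int_\Omega(|b|^3+|c|^3)$.

We bound the other terms in \eqref{cancelled}. Proposition~\ref{prop:burnett} and \eqref{trilinear} give
\begin{align*}
|\br{R^\perp,\tr\varphi_1}|+|\br{\Gamma(f_1,R^\perp)+\Gamma(R^\perp,f_1),\varphi_1}|&\ls\big(\nm{R^\perp}_3+\nm{R^\perp}_\cH\big)\Theta,\\
|\br{\Gamma(g,R)^\perp,\varphi_1}|&\ls\big(\nm g_3\nm{PR}_3+\nm g_\psi\nm{R^\perp}_\cH\big)\Theta\ls\eta X\Theta,
\end{align*}
and $|\br{S,\varphi_1}|\ls Z\Theta$. Since $\br{\varphi_1,v\cdot n}_v=0$, we may subtract $\pp R$ from $R$ in the boundary integral. Thus
\[
\Big|\int_\Sigma R\varphi_1\ud\Sigma\Big|\ls\big(|(1-\pp)R|_{\Sigma_+}+|q|_{\Sigma_-}\big)\Theta.
\]
With Lemma~\ref{lem:energy}, we conclude that $\nm{(b,c)}_{L^3}\ls\nm{R^\perp}_3+\eta X+Z$.

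Finally, take $\varphi=\xi\cdot v$ in \eqref{weak}, now with an arbitrary $\xi\in W_0^{1,3/2}$. This gives $\int_\Omega p\,\nx\cdot\xi=-\br{R^\perp,A:\nx\xi}$. The divergence maps $W^{1,3/2}_0$ onto the mean-zero functions in $L^{3/2}$ \cite[Chapter III]{Galdi}. So $p$ differs from its mean by $O(\nm{R^\perp}_3)$ in $L^3$. The condition $\br{R,1}=0$ says that $p$ and $c$ have the same mean, which completes the proof.
\end{proof}

\subsection{Pointwise Estimate}\label{sec:pointwise}

For $\sg\ge0$ and constants $\lambda,\rho_0$, define
\[
\cA f=-\Gamma(\sg,f)+\lambda\one_{\{|v|\le\rho_0\}}f.
\]
Fix a smooth convex $\beta_1$ with $\beta_1=0$ on $(-\infty,0]$ and $\beta_1'=1$ on $[1,\infty)$. Put $\beta_\delta(y)=\delta\beta_1(y/\delta)$, so that $\beta_\delta(y)\to y_+$ and $|y\beta_\delta'(y)-\beta_\delta(y)|\le\delta$.

\begin{lemma}\label{lem:A}
There are $\eta_0,\lambda,\rho_0,c_0>0$, depending only on $\cB$, such that the following holds when $\sg\ge0$ and $\nm{\sg-1}_\psi\le\eta_0$. For $f\in\cH$ and $0\le\varphi\in C_c^\infty$,
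\begin{gather}
\cA\psi\ge c_0\nu\psi,\qquad\br{\cA f,f}_v\ge c_0|f|_\cH^2,\qquad\br{\cA f,f_+}_v\ge c_0|f_+|_\cH^2,\label{A}\\
\br{\cA f,\beta_\delta'(f)\varphi}_v\ge\br{\cA\beta_\delta(f),\varphi}_v-\delta\br{|\cA1|,\varphi}_v.\label{kato}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:barrier}(i) and (ii), the first bound holds for $|v|>\rho_0$ if $\rho_0$ is large and $\eta_0$ is small. It holds for $|v|\le\rho_0$ if $\lambda$ is large. The second follows from \eqref{dirichlet} and \eqref{trilinear}, since $|Pf|_2\le|\one_{\{|v|\le\rho_0\}}f|_2+o(1)|f|_\cH$ as $\rho_0\to\infty$.

For $f\in C_c^\infty$, \eqref{carleman} gives
\[
\cA f=f\,\cA1-\mu^{-1}\,\mathrm{p.v.}\!\int K_{\mu\sg}(v,z)\,\mu(v+z)\big[f(v+z)-f(v)\big]\ud z,\qquad K_{\mu\sg}\ge0.
\]
Convexity then yields $\beta_\delta'(f)\cA f\ge\cA\beta_\delta(f)-\delta|\cA1|$ pointwise. This gives \eqref{kato} by density. Multiplying the pointwise inequality by $f_+$ and letting $\delta\to0$ gives $\br{\cA f,f_+}_v\ge\br{\cA f_+,f_+}_v$. This also extends to $\cH$ by density, and proves the third bound.
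\end{proof}

From now on $\cA$ is as in Lemma~\ref{lem:A}, with $\sg=\sg(x,v)$.

\begin{lemma}[Maximum principle]\label{lem:max}
Let $W\in\cW$ satisfy $(\e\,\tr+\cA)W=J$ with $\nm{\nu^{-1/2}J}_2<\infty$, and $W\le0$ on $\Sigma_-$. Put $E=\{W>0\}$.
\begin{enumerate}
\item[(i)] If $J\le0$ on $E$, then $W\le0$.
\item[(ii)] If $J\le1$ on $E$ and $E\subset\{|v|\le\rho\}$, then $W\le C_\rho\big(\e^{-3}|E|\big)^{\varsigma}\psi$, where $\varsigma>0$ depends only on $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:green}(a) and \eqref{A} give
\begin{align}\label{level-energy}
c_0\nm{W_+}_\cH^2\le\br{J,W_+},
\end{align}
which proves (i).

For (ii), rescale $x$ so that $\e=1$. Measures are multiplied by $\e^{-3}$, and no constant below depends on the rescaled domain. For $k\ge0$, let $W_k=W-k\psi$, $E_k=\{W_k>0\}$ and $w_k=(W_k)_+$. Since $\cA\psi\ge0$, the source for $W_k$ is at most $1$ on $E_k$. Thus \eqref{level-energy} yields $\nm{w_k}_\cH\le C_\rho|E_k|^{1/2}$.

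Apply \eqref{green} to $W_k$ with $\beta=\beta_\delta$ and $\varphi\ge0$. The boundary term is nonnegative, because $W_k\le0$ on $\Sigma_-$. Use \eqref{kato} and let $\delta\to0$:
\[
-\br{w_k,\tr\varphi}+\br{\cA w_k,\varphi}\le\br{\one_{E_k},\varphi}\qquad\text{for }0\le\varphi\in C_c^\infty(\R^6).
\]
Extend $w_k$ and $\cA w_k$ by zero for $x$ outside the domain. Let $\chi(v)\ge0$ be a cutoff equal to $1$ for $|v|\le\rho$, and let $\Lambda=1+(-\Delta_v)^s$. Replacing $\varphi$ by $\chi\varphi/\mu$, we obtain in $\mathcal D'(\R^6)$
\[
(\tr+\Lambda)w_k\le h:=\Lambda w_k-\chi\cA w_k+\one_{E_k}.
\]
By \eqref{coercive} and \eqref{trilinear}, $\nm h_{L^2_xH^{-s}_v}\le C_\rho|E_k|^{1/2}$.

Lions' variational theorem \cite{Lions} gives $U\in L^2_xH^s_v$ with $(\tr+\Lambda)U=h$ and $\nm U_{L^2_xH^s_v}\ls\nm h_{L^2_xH^{-s}_v}$. We claim that $w_k\le U$. Let $V$ be a mollification of $w_k-U$ in $x$, so that $(\tr+\Lambda)V\le0$. Test this inequality with $\chi(v/j)V_+$. The transport term vanishes, and $j\to\infty$ gives $\int V_+\Lambda V\le0$. Hence $V_+=0$, which proves the claim.

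By \eqref{bouchut} and Sobolev embedding, there is $\ell>2$ with $\nm{w_k}_{L^\ell}\le\nm U_{L^\ell}\le C_\rho|E_k|^{1/2}$. As $\psi\ge1$,
\[
(k'-k)\,|E_{k'}|^{1/\ell}\le C_\rho|E_k|^{1/2}\qquad\text{for }k'>k\ge0.
\]
The De Giorgi--Stampacchia iteration along the levels $k(1-2^{-j})$ now gives $|E_k|=0$ for $k=C_\rho|E_0|^{\frac12-\frac1\ell}$, with a larger $C_\rho$.
\end{proof}

\begin{lemma}[Pointwise estimate]\label{lem:pointwise}
Let $M\ge1$ and $d\ge0$. Suppose that $R\in\cW_b$ satisfies
\[
|(\e\,\tr+\cA)R|\le\big(M\br v^{-2s}\nm R_\psi+d\big)\nu\psi,\qquad |R|\le\big(M|\pp R|+d\big)\psi\ \ \text{ on}\ \ \Sigma_-.
\]
Then $\nm R_\psi\le C_M\big(\e^{-1}\nm R_3+d\big)$.
\end{lemma}

\begin{proof}
Normalize $\nm R_\psi=1$. We show that $\tau:=\e^{-1}\nm R_3+d$ cannot be smaller than a positive constant independent of $\e$ and $\sg$. Suppose that $\tau$ is small.

\emph{Step 1: barriers.} Let $\delta\in(0,1)$, and let $\omega(x,v)$ be smooth with $0\le\omega\le1$ and $\omega=1$ for $|v|\ge\rho$. We claim that, if $\tau$ is small in terms of $\delta,\omega,M$, then
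\begin{align}\label{claim}
|R|\le(\omega+\delta)\psi\ \text{ on }\Sigma_-\quad\Longrightarrow\quad|R|\le(\omega+2\delta)\psi\ \text{ in }\Omega\times\R^3\text{ and on }\Sigma.
\end{align}
Let $W=\pm R-(\omega+\delta)\psi$. The set $\{W>0\}$ lies in $\{|v|\le\rho,\ |R|>\delta\}$, so its measure is at most $C_\rho\delta^{-3}\e^3\tau^3$. Write $\omega\psi=\psi-(1-\omega)\psi$. Then Lemma~\ref{lem:barrier} bounds $(\e\,\tr+\cA)W$ by $C_{\omega,M}\nu\psi$. Lemma~\ref{lem:max}(ii), applied to a multiple of $W$, gives \eqref{claim}.

\emph{Step 2: the wall.} Choose $\omega$ equal to $1$ on $\Sigma_-$, and equal to $0$ on the part of $\Sigma_+$ where $v\cdot n\ge\rho^{-1}$ and $|v|\le\rho-1$. The hypothesis of \eqref{claim} holds because $|R|\le\psi$. So $|R|\le2\delta\psi$ on that part, and $|\pp R|\le C\delta+o(1)$ as $\rho\to\infty$. Fix $\rho$ and $\delta$ so that $M|\pp R|\le\frac1{16}$. For $\tau\le\frac1{16}$, the boundary condition gives $|R|\le\frac18\psi$ on $\Sigma_-$.

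\emph{Step 3: bounded velocities.} Choose $\rho_1$ with $M\br v^{-2s}\le c_0/4$ for $|v|\ge\rho_1$. Apply \eqref{claim} with $\delta=\frac18$ and a function $\omega(v)$ vanishing for $|v|\le\rho_1$. We obtain $|R|\le\frac14\psi$ for $|v|\le\rho_1$.

\emph{Step 4: large velocities.} The function $W=\pm R-\frac12\psi$ is negative on $\Sigma_-$ and for $|v|\le\rho_1$. For $|v|\ge\rho_1$ and $\tau\le c_0/4$, \eqref{A} gives $(\e\,\tr+\cA)W\le0$. By Lemma~\ref{lem:max}(i), $\nm R_\psi\le\frac12$, a contradiction.
\end{proof}

\subsection{Well-Posedness}\label{sec:wellposed}

Let $\mathcal Y$ be the Banach space of pairs $(J,r)$ with norm $\nm{J/\nu}_\psi+\nm r_\psi$.

\begin{lemma}[Fredholm alternative]\label{lem:fredholm}
Let $|m|\le M\psi$, and let $K$ be a linear operator with
\begin{align}\label{K-small}
|KR|\le M\br v^{-2s}\nu\psi\,\nm R_\psi .
\end{align}
Consider the problem $(\e\,\tr+\cA-K)R=J$, with $R=m\pp R+r$ on $\Sigma_-$. If its only solution in $\cW_b$ for $(J,r)=0$ is zero, then it has a solution in $\cW_b$ for every $(J,r)\in\mathcal Y$.
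\end{lemma}

\begin{proof}
Here $\e$ is fixed, and constants may depend on it. For $0\le t\le1$, put
\[
T_tR=\big((\e\,\tr+\cA-tK)R,\ R|_{\Sigma_-}-t\,m\pp R\big),\qquad\mathcal X=\{R\in\cW_b:T_0R\in\mathcal Y\}.
\]
We first solve $T_0R=(J,r)$. On test functions $\varphi\in C_c^\infty(\R^6)$ vanishing on $\Sigma_+$, the bilinear form $-\e\br{R,\tr\varphi}+\br{\cA R,\varphi}$ is at least $c_0\nm\varphi_\cH^2+\frac\e2|\varphi|_{\Sigma_-}^2$ when $R=\varphi$. By Lions' theorem, there is $R\in L^2(\Omega;\cH)$ for which this form equals $\br{J,\varphi}-\e\int_{\Sigma_-}r\varphi\ud\Sigma$. Then $R\in\cW$, and \eqref{green} shows that $T_0R=(J,r)$.

Lemma~\ref{lem:max}(i), applied to $\pm R-C\nm{(J,r)}_{\mathcal Y}\psi$, gives uniqueness and $\nm R_\psi\ls\nm{(J,r)}_{\mathcal Y}$. Thus $\mathcal X$ is a Banach space with norm $\nm{T_0R}_{\mathcal Y}$. By the energy identity its unit ball is also bounded in $\cW$, hence relatively compact for $\nm\cdot_3$.

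The operators $T_t:\mathcal X\to\mathcal Y$ are bounded and depend continuously on $t$. By Lemma~\ref{lem:pointwise},
\[
\nm R_{\mathcal X}\ls\nm{T_tR}_{\mathcal Y}+\nm R_\psi\ls\nm{T_tR}_{\mathcal Y}+\nm R_3 .
\]
Each $T_t$ therefore has closed range and finite-dimensional kernel. The index of such operators is locally constant \cite[Chapter IV, \S5]{Kato}, and $T_0$ is invertible. So $T_1$ has index zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:burnett}]
Lemmas~\ref{lem:max}--\ref{lem:fredholm} remain true for functions of $v$ alone, with the transport term and the boundary conditions deleted, and with $\e=1$. In their proofs, the Sobolev and Rellich theorems for $H^s(\R^3)$ replace \eqref{bouchut}, the Lax--Milgram theorem replaces that of Lions, and Step 2 is omitted.

Take $\sg=1$ and $Kf=\lambda\one_{\{|v|\le\rho_0\}}f+\Gamma(f,1)-Pf$. Then \eqref{K-small} holds by Lemma~\ref{lem:barrier}(iii), and $\cA-K=L+P$ is injective on $\cH$ by \eqref{coercive}. Hence $(L+P)f=A$ and $(L+P)f=B$ have solutions with $|f|\ls\psi$. By injectivity, these solutions are $\hat A$ and $\hat B$.
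\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:remainder}]
Let $\eta_1\le\eta_0$, so that $\nm{\sg-1}_\psi\le\eta_0$. The equation $\cL R=S$ is equivalent to
\begin{align}\label{split}
(\e\,\tr+\cA)R=KR+\e S,\qquad KR=\lambda\one_{\{|v|\le\rho_0\}}R+\Gamma(R,1+\e f_1)-\e P\Gamma(g,R).
\end{align}
By Lemma~\ref{lem:barrier}(iii) and \eqref{conservation}, $K$ satisfies \eqref{K-small} with $M$ independent of $\e$ and $g$. Lemma~\ref{lem:pointwise} gives \eqref{est-infty} and fixes $C_1$.

By \eqref{interpolation}, Young's inequality and Lemma~\ref{lem:energy}, for every $\delta>0$,
\[
\nm{R^\perp}_3\ls\big(\e\nm R_\psi\big)^{\frac13}\big(\e^{-\frac12}\nm{R^\perp}_\cH\big)^{\frac23}\le\delta\e\nm R_\psi+C_\delta(\eta X+Z).
\]
Lemmas~\ref{lem:energy} and~\ref{lem:kernel} then yield $X\le C\delta\e\nm R_\psi+C_\delta(\eta X+Z)$. Choosing first $\delta$ and then $\eta_1$ small proves \eqref{est-X}. Together, \eqref{est-X} and \eqref{est-infty} give uniqueness.

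For existence, replace $KR$ by $KR-\br{R,1}$ in \eqref{split}, and drop the constraint $\br{R,1}=0$. For admissible data, pairing the modified equation with $1$ gives $|\Omega|\br{R,1}=0$, by \eqref{conservation} and the zero flux of $q$. So the modified problem has the same solutions as \eqref{remainder}. In particular its kernel is trivial, and Lemma~\ref{lem:fredholm} applies.
\end{proof}

\section{Diffusive Limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the convex set
\[
\mathcal C=\big\{g:\ \e^{\frac12}\nm g_\psi+\nm g_3\le\tfrac12\eta_1,\ \ 1+\e(f_1+g)\ge0\big\},
\]
which is closed for $\nm\cdot_3$. For small $\e$ it contains $(\e^{-1}+f_1)_-$, since $(\e^{-1}+f_1)_-\le\e f_1^2$. By \eqref{source1}, we also have $\eta\le\eta_1$ for every $g\in\mathcal C$. Let $R=R[g]$ be the solution of \eqref{remainder} with data $(S_1,r_1)$.

\emph{Step 1: uniform bounds.} Apply \eqref{est-X} to $\widetilde R=R-\e f_2$, and \eqref{est-infty} to $R$. By Lemma~\ref{lem:source} and $\nm{f_2}_\psi\ls1$,
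\[
X(\widetilde R)\le\frac\e{2C_1}\nm R_\psi+C\e,\qquad\e\nm R_\psi\le C_1X(\widetilde R)+C\e .
\]
Hence, uniformly in $g\in\mathcal C$,
\begin{align}\label{uniform}
\nm R_3\ls\e,\qquad\nm R_\psi\ls1,\qquad\nm{\widetilde R^\perp}_\cH\ls\e^{\frac32}.
\end{align}

\emph{Step 2: a fixed point.} Define $\Phi(g)=\max\{R[g],\,-\e^{-1}-f_1\}$. Since $|\Phi(g)|\le|R[g]|+\e f_1^2$, \eqref{uniform} shows that $\Phi$ maps $\mathcal C$ into itself for small $\e$. For fixed $\e$, the functions $R[g]$ are bounded in $\cW$ and in $\nm\cdot_\psi$. So $\Phi(\mathcal C)$ is relatively compact for $\nm\cdot_3$.

To prove continuity, let $g_j\to g$ in $\mathcal C$. Along a subsequence, $R[g_j]$ converges for $\nm\cdot_3$ and weakly in $\cW$. The traces, divided by $\psi$, converge weak-$*$ in $L^\infty$, and \eqref{green} identifies the limit trace. For a test function $\varphi$,
\[
|\br{\Gamma(g_j-g,R[g_j])^\perp,\varphi}|\le C_\varphi\nm{g_j-g}_2\nm{R[g_j]}_\cH\to0 .
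\]
The limit thus solves \eqref{remainder} with coefficient $g$, and equals $R[g]$ by uniqueness. Schauder's theorem gives $g\in\mathcal C$ with $\Phi(g)=g$.

\emph{Step 3: nonnegativity.} Let $R=R[g]$ and $\sff=1+\e(f_1+R)$. The fixed point relation says that $\e g=\e R+\sff_-$ and $\sg=\sff_+$. Using $P\Gamma(R,R)=0$ and the definition of $S_1$, we rewrite \eqref{split} as
\begin{align}\label{modified}
\e\,\tr\sff=\Gamma(\sff_+,\sff)-J_0,\qquad J_0=\Gamma(\sff_-,1+\e f_1)+\e P\Gamma(\sff_-,R).
\end{align}
By Lemma~\ref{lem:barrier}(iii) and \eqref{conservation}, $|J_0|\le C\br v^{-2s}\nu\psi\nm{\sff_-}_\psi$. Fix $\rho_2\ge\rho_0$ with $C\br v^{-2s}\le c_0/2$ for $|v|\ge\rho_2$.

Since $\nm{\sff-1}_\psi\ls\e$, for small $\e$ we have $\sff>0$ for $|v|\le\rho_2$, and $\sff=m\pp\sff>0$ on $\Sigma_-$. Put $W=-\sff-\frac12\nm{\sff_-}_\psi\psi$. Then $W\le0$ on $\Sigma_-$. On the set $\{W>0\}\subset\{|v|>\rho_2\}$ we have
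\[
(\e\,\tr+\cA)W=J_0-\tfrac12\nm{\sff_-}_\psi\cA\psi\le0.
\]
Lemma~\ref{lem:max}(i) yields $\nm{\sff_-}_\psi\le\frac12\nm{\sff_-}_\psi$, so $\sff_-=0$.

\emph{Step 4: conclusion.} By \eqref{modified}, $F^\e=\mu\sff\ge0$ solves the equation in \eqref{boltzmann}. The boundary condition holds by the definition of $r_1$, and the mass is $|\Omega|$ because $\br{f_1,1}=\br{R,1}=0$. The first two bounds in \eqref{uniform} give \eqref{main}. Finally, $A$ and $B$ are orthogonal to $\cN$, so
\[
\e^{-2}\int(A,B)F^\e\ud v=\br{(A,B),f_2}_v+\e^{-1}\br{(A,B),\widetilde R^\perp}_v .
\]
Thus \eqref{laws} follows from \eqref{f2-moments} and the last bound in \eqref{uniform}.
\end{proof}

\section{Fixed Knudsen Number Problem}\label{sec:fixed}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
After the dilation $x\mapsto x/\e$, we may assume $\e=1$, with wall data $\e u_w$ and $\e\theta_w$. Constants now depend on the dilated domain. We apply Section~\ref{sec:remainder-est} with $u=0$ and $\theta=0$, so that $f_1=0$ and nondegeneracy is automatic. The data of the remainder problem are $S=0$ and $r=m-1$. They are admissible, and $\nm{m-1}_\psi\ls\alpha$ for small $\alpha$.

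For small $\alpha$, Theorem~\ref{thm:remainder} applies to every $g\in\mathcal C$, and $0\in\mathcal C$. Estimates \eqref{est-X} and \eqref{est-infty} give
\[
X(R[g])+\nm{R[g]}_\psi\ls\alpha .
\]
Hence $\Phi(g)=\max\{R[g],-1\}$ maps $\mathcal C$ into itself. It is continuous and compact by Step 2 of Section~\ref{sec:limit}, so it has a fixed point. Step 3 requires only that $\nm{\sff-1}_\psi$ be small, and here $\nm{\sff-1}_\psi\ls\alpha$. Therefore $F=\mu(1+R)$ is a nonnegative solution, and $|F-\mu|\ls\alpha\mu^{3/4}$.
\end{proof}

\end{document}
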